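\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cl}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Rigidity of static domains without Killing spinors]{Rigidity of static domains without Killing spinors via a nonlinear Witten argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

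\begin{abstract}
We prove a positive mass theorem, in every dimension $n\geq3$, for spin manifolds modeled at infinity on any static domain whose conformal compactification is $C^2$-close to that of hyperbolic space, or of a hyperbolic domain bounded by an equidistant hypersurface. These models form infinite dimensional families, and in general they have neither symmetries nor Killing spinors. Closeness is required only of the model: the manifold itself may be far from it, and may have horizons and arbitrary further ends. In particular, the static vacuum solution with a prescribed nearly round conformal infinity is the unique state of least energy in the spin category. The proof uses a nonlinear Dirac equation in which the spinor determines a map to the model.
\end{abstract}

\maketitle

\section{Introduction and the rigidity statements}\label{intro}

Let $b$ be a Riemannian metric in dimension $n\geq3$ and let $V$ be a positive function. The Lorentzian metric $-V^2dt^2+b$ solves the vacuum Einstein equations with cosmological constant $-n(n-1)/2$ exactly when
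\begin{equation}\label{static}
\nabla_b^2V=V(\Ric_b+nb),\qquad \Delta_bV=nV.
\end{equation}
One then calls $(b,V)$ \emph{static}. In the presence of a boundary, such as the end-of-the-world brane of the AdS/BCFT correspondence \cite{Ta}, Almaraz and de Lima \cite{AdL2} add the conditions
\begin{equation}\label{staticbd}
\Pi_b=\lambda b,\qquad \partial V/\partial\eta=\lambda V,
\end{equation}
where $\eta$ is the outward unit normal, $\Pi_b=\nabla\eta$ is the second fundamental form and $\lambda$ is a constant. A solution of \eqref{static} and \eqref{staticbd} will be called a \emph{static domain}.

Static domains are critical points of the energy under the constraints $R=-n(n-1)$ and $H=(n-1)\lambda$. The question raised at the outset of \cite{AdL2} is which of them are \emph{rigid}, in the sense that no other manifold with the same behavior at infinity satisfies $R\geq-n(n-1)$ and $H\geq(n-1)\lambda$. The stronger property one hopes for is a positive mass theorem, which says that the static domain is the unique absolute minimum of the energy.

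This is known for a short list of explicit and highly symmetric models. For hyperbolic space, Witten's method \cite{Wi} was adapted in \cite{MO,Wa,CH}, and the spin assumption has since been removed; see \cite{CD,BW,HKLZ}. Domains in hyperbolic space with non-compact umbilical boundary were treated with spinors in \cite{AdL1,AdL2}. For the Horowitz--Myers solitons \cite{HM} the inequality is due to Brendle and Hung \cite{BH}.

Most static solutions are not of this kind. Anderson, Chru\'sciel and Delay \cite{ACD1,ACD2} showed that every nearly round metric on $\Sp^{n-1}$ is the conformal infinity of a complete static metric, which generically has no symmetries. To our knowledge, none of these metrics other than hyperbolic space has been shown in the literature to minimize the energy, or even to be rigid. Witten's method is sharp only on models with Killing spinors, and these models have none. In fact, for $n=3$ their holographic energy is negative \cite{HW}; see also \cite{CS}. The closest results we know are the following. For $n=3$, Chru\'sciel and Wutte \cite{CW} prove the positivity of a weighted version of the holographic energy. Jouttij\"arvi, Kr\"oncke and Yudowitz \cite{JKY} relate minimality among \emph{nearby} metrics to stability under a geometric flow. In the converse direction, Huang and Jang \cite{HJ} show that minimizers of the mass are static.

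We prove the positive mass theorem for all static domains in a neighborhood of the hyperbolic ones. Write $\Hy^n=\{x_0=\sqrt{1+r^2}\}\subset\R^{1,n}$, where $r^2=x_1^2+\dots+x_n^2$, and let $\mathring b$ be the hyperbolic metric. For $s\in\R$ put
\[
\Hy^n_s=\{x_1\leq s\},\qquad\Sigma_s=\{x_1=s\},\qquad s=\tan\theta,\qquad\lambda_s=\sin\theta,
\]
with $|\theta|<\pi/2$. Then $(\Hy^n_s,\mathring b,x_0)$ is a static domain with $\lambda=\lambda_s$ \cite{AdL2}. We also allow $s=\infty$, meaning that $\Hy^n_s=\Hy^n$, $\Sigma_s=\emptyset$ and $\theta=\pi/2$. The map $q=(1,x_1,\dots,x_n)/x_0$ identifies $\Hy^n$ with the hemisphere $\{q_0>0\}$ of $\Sp^n$, and $x_0^{-2}\mathring b$ with the round metric $\mathring h$. Let $L\subset\Sp^n$ be the closure of $\Hy^n_s$.

\begin{definition}\label{def:model}
An \emph{$\eps$-model} is a smooth solution $(b,V)$ of \eqref{static} and \eqref{staticbd} on $\Hy^n_s$, with $\lambda=\lambda_s$, such that $h=V^{-2}b$ and $\beta=x_0/V$ are of class $C^2$ on $L$ and
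\[
\|h-\mathring h\|_{C^2(L)}+\|\beta-1\|_{C^2(L)}\leq\eps .
\]
The metric induced by $h$ on $L_\infty=L\cap\{q_0=0\}$ is its \emph{conformal infinity}.
\end{definition}

The conformal infinity need not be round or conformally flat, so $b-\mathring b$ need not decay.

\begin{definition}\label{def:as}
Let $(M^n,g)$ be a smooth, connected, complete Riemannian manifold, possibly with boundary. It is \emph{modeled on $(b,V)$} if it has an end $M_{\rm ext}$ with a chart $F:\Hy^n_s\cap\{r\geq r_0\}\to M_{\rm ext}$, under which $\Sigma_s$ corresponds to $\partial M$, such that $e=F^*g-b$ satisfies
\begin{equation}\label{decay}
|e|_b+|\nabla^be|_b=O(r^{-\sigma}),\qquad\sigma>n/2,
\end{equation}
and $V(R_g+n(n-1))$ and $V(H_g-(n-1)\lambda_s)$ are integrable over $M_{\rm ext}$ and $M_{\rm ext}\cap\partial M$ respectively. Let $\Sigma$ be the component of $\partial M$ meeting $M_{\rm ext}$. The \emph{dominant energy conditions} are
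\begin{equation}\label{dec}
R_g\geq-n(n-1),\qquad H_g\geq(n-1)\lambda,\qquad
\lambda=\begin{cases}\lambda_s&\text{on }\Sigma,\\-1&\text{on }\partial M\setminus\Sigma.\end{cases}
\end{equation}
\end{definition}

Nothing is assumed about the other ends, and $\partial M\setminus\Sigma$ may for instance consist of minimal horizons. Our main result is Theorem \ref{main}. It provides $\eps=\eps(n,s)>0$ such that every spin manifold which is modeled on an $\eps$-model and satisfies \eqref{dec} has non-negative mass, and has zero mass only if it is the model. The constant $\eps$ does not depend on $(M,g)$. Here are two consequences.

\begin{theorem}\label{rigid}
Let $(M,g)$ be a spin manifold which is modeled on an $\eps(n,s)$-model $(b,V)$ and satisfies \eqref{dec}. If \eqref{decay} holds with $\sigma>n$, and in particular if $g=b$ on $M_{\rm ext}$, then $(M,g)$ is isometric to $(\Hy^n_s,b)$.
\end{theorem}

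\begin{proof}
The integrals in \eqref{mass} below are $O(r^{n-\sigma})$. So the mass vanishes and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{ground}
Let $\bar h$ be a metric on $\Sp^{n-1}$ which is sufficiently close to the round one in the $C^\infty$ topology, and let $(b,V)$ be the static solution of \cite{ACD1,ACD2} with conformal infinity $\bar h$. Among all spin manifolds which are modeled on $(b,V)$ and satisfy \eqref{dec}, it is the unique one of least mass.
\end{corollary}

The corollary is deduced in Section \ref{examples}, where we also describe $\eps$-models with boundary.

\begin{remark}
It is enough that the universal cover of $M$ be spin. Indeed, $M_{\rm ext}$ is simply connected, so it lifts to the cover, and the theorem allows other ends. In the equality case the cover has only one end, so it is trivial. Thus there is no topological assumption when $n=3$.
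\end{remark}

\begin{remark}
Some restriction on the model is necessary. Over a rectangular torus, a Horowitz--Myers soliton in which a longer circle is contracted is static but does not minimize the mass \cite{HM}. We do not know how large $\eps$ may be, nor whether the spin assumption can be dropped for $n\geq4$. The horospherical domains of \cite{AdL2} are not considered here.
\end{remark}

The idea of the proof is as follows. A full frame of Killing spinors of $\Hy^n$, evaluated at a point, determines that point and an orthonormal basis there. So a spinor of the same type on $M$ defines a map to the model, wherever it is close to a certain cone. We use this map to put the connection of the model into the Killing equation and into Witten's boundary term. Both become nonlinear in the spinor, and by the static equations the resulting errors are quadratic in the distance from the cone. A Poincar\'e inequality, with a constant independent of $M$, then absorbs them. On the cone, our boundary term is a Hamiltonian boundary term with a reference connection, of the kind studied in \cite{CNT}. Modified Killing connections also occur in ``fake supergravity'' \cite{FNSS}, but there they are linear and are built from matter fields.

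Section \ref{sec:mass} treats the compactified model and the mass, and states the main theorem. Section \ref{spinors} develops the nonlinear spinor calculus. The main theorem is proved in Section \ref{proof}, and Section \ref{examples} contains the examples. Throughout, $C$ and the implied constants in $O(\eps)$ depend only on $n$ and $s$, and $\eps$ is small. Indices $i,j,k,l$ run from $1$ to $n$ and are summed when repeated.

\section{The optical metric and the mass functional}\label{sec:mass}

Fix an $\eps$-model and put $z=1/V=\beta q_0$. As in \cite{HW}, we write the static equations in terms of $z$ and the \emph{optical metric} $h$. Set
\begin{align*}
\mathcal E&=z\Ric_h+(n-1)\nabla_h^2z,\\
\mathcal R&=z^2R_h+2(n-1)z\Delta_hz-n(n-1)(|dz|_h^2-1).
\end{align*}
Where $z\neq0$ we have $\mathcal R=R_{z^{-2}h}+n(n-1)$. Equations \eqref{static} say that $z^{-2}(dt^2+h)$ is Einstein with constant $-n$. By the formula for a conformal change, they give $\mathcal E=0$ and $\mathcal R=0$ on $L$.

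Let $\gamma_0,\dots,\gamma_n$ be the standard basis of $\R^{n+1}$. The boundary of $L$ lies in the great spheres $m^\perp\cap\Sp^n$, where
\begin{equation}\label{walls}
m=\gamma_0,\qquad\text{or, if }s<\infty,\qquad m=\cos\theta\,\gamma_1-\sin\theta\,\gamma_0 .
\end{equation}
We call these the \emph{walls} $\Gamma_\infty$ and $\Gamma_s$. On each wall put $\lambda=-\langle m,\gamma_0\rangle$, which equals $-1$ and $\lambda_s$ respectively, and let $\nu$ be the $h$-unit normal on the side of $m$. On the part of each wall contained in $L$,
\begin{equation}\label{wallcond}
\Pi_h=0,\qquad dz(\nu)=-\lambda .
\end{equation}
On $\Gamma_s$ this restates \eqref{staticbd}. On $\Gamma_\infty$ it holds because $\mathcal E=\mathcal R=0$ gives $\nabla_h^2z=0$ and $|dz|_h=1$ there.

We will use the polar coordinates
\[
q_0=\varrho\cos\phi,\qquad q_1=\varrho\sin\phi,
\]
in which $L=\{-\pi/2\leq\phi\leq\theta\}$. Define $\delta(q)=0$ for $q\in L$, and $\delta(q)=\dist(q,L_\infty)$ for $q\notin L$. This function is lower semicontinuous.

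\begin{lemma}\label{extension}
There are extensions of $h$ and $\beta$ to $\Sp^n$, and a bundle isometry $\mathcal I:(T\Sp^n,\mathring h)\to(T\Sp^n,h)$, such that, with $z=\beta q_0$:
\begin{enumerate}
\item $h-\mathring h$, $\beta-1$ and $\mathcal I-{\rm Id}$ are $O(\eps)$ in $C^2(\Sp^n)$;
\item on the whole of each wall, \eqref{wallcond} holds and $\mathcal Im=\nu$;
\item $|\mathcal E|\leq C\eps\delta$ and $|\mathcal R|\leq C\eps\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply a bounded $C^2$ extension operator to $h-\mathring h$ and $\beta-1$. If $s<\infty$, we must correct the result along the half-walls $\{\phi=\pi/2\}$ and $\{\phi=\theta+\pi\}$.

Let $a_0\in C^2$ and $a_1\in C^1$ be functions on a wall which vanish on its intersection with $L$. Use a partition of unity and coordinates $(y,t)$ in which the wall is $\{t=0\}$, and let $\rho$ be a mollifier. The function
\[
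a_0(y)+t\int a_1(y-tv)\rho(v)\,dv
\]
has value $a_0$ and $t$-derivative $a_1$ on the wall. Integrating by parts in $v$ shows that it is $C^2$, with norm at most $C(\|a_0\|_{C^2}+\|a_1\|_{C^1})$, and that its $2$-jet vanishes on the edge $\{\varrho=0\}$. It therefore stays $C^2$, with a similar bound, when multiplied by a cutoff function of $\phi$. So we can prescribe $a_0$ and $a_1$ by a correction supported in a thin sector around the half-wall.

On both walls, $\Pi_h$ is $O(\eps)$ in $C^1$ and vanishes on $L$. We remove it by correcting the normal derivative of $h$. On $\Gamma_\infty$ we correct the value of $\beta$ to $|dq_0|_h^{-1}$. On $\Gamma_s$ we have
\[
dz(\nu)+\lambda=\big(\beta\,dq_0(\nu)+\lambda\big)+q_0\,d\beta(\nu),
\]
and the first bracket is $O(\eps)$ in $C^2$ and vanishes on the edge. Hence $(dz(\nu)+\lambda)/q_0$ is $O(\eps)$ in $C^1$, and we remove it by correcting the normal derivative of $\beta$.

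By \eqref{wallcond}, the walls meet at the same angle for $h$ and for $\mathring h$. So the two requirements $\mathcal Im=\nu$ are compatible on the edge. We obtain $\mathcal I$ by composing the symmetric isometry with a small rotation, chosen first on the edge, then on each wall, and then on $\Sp^n$.

It remains to prove (3). Insert $z=\beta q_0$ in $\mathcal E$ and $\mathcal R$, and subtract the same expressions for $(\mathring h,q_0)$, which vanish on all of $\Sp^n$. This gives
\[
\mathcal E=\mathcal E_1+q_0\mathcal E_0,\qquad\mathcal R=\mathcal R_2+q_0\mathcal R_1+q_0^2\mathcal R_0,
\]
where $\mathcal E_j$ and $\mathcal R_j$ are $O(\eps)$ in $C^j$. Let $q'\in L_\infty$. Then $\mathcal E_1(q')=0$, so $|\mathcal E(q)|\leq C\eps|q-q'|$. Also, $\mathcal R$ has a first order Taylor expansion at $q'$ with remainder $O(\eps|q-q'|^2)$. The Taylor polynomial is zero, since $\mathcal R$ vanishes on $L$ and $L$ contains an open cone at $q'$. Now take $q'$ nearest to $q$.
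\end{proof}

The mass is defined as in \cite{CH,AdL2}. Let $S_r^{n-1}$ be the part of the coordinate sphere lying in $\Hy^n_s$, with outward unit normal $\mu$. Let $S_r^{n-2}\subset\Sigma_s$ be its boundary, with outward unit conormal $\vartheta$ in $\Sigma_s$. All these objects refer to $b$. Put
\[
\mathbb U=V(\dv_be-d\tr_be)-e(\nabla V,\cdot)+\tr_be\,dV,
\]
and
\begin{equation}\label{mass}
\mathfrak m=\lim_{r\to\infty}\left[\int_{S^{n-1}_r}\mathbb U(\mu)-\int_{S_r^{n-2}}Ve(\eta,\vartheta)\right].
\end{equation}
The limit exists by Lemma \ref{flux} below. The model itself, in its own chart, has mass zero. The following theorem holds in every chart as in Definition \ref{def:as}.

\begin{theorem}\label{main}
For every $n\geq3$ and $s\in\R\cup\{\infty\}$ there is $\eps=\eps(n,s)>0$ with the following property. Let $(b,V)$ be an $\eps$-model on $\Hy^n_s$, and let $(M,g)$ be a spin manifold modeled on $(b,V)$ which satisfies \eqref{dec}. Then $\mathfrak m\geq0$. If $\mathfrak m=0$, then $(M,g)$ is isometric to $(\Hy^n_s,b)$.
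\end{theorem}

\section{Nonlinear spinor calculus on manifolds with boundary}\label{spinors}

\subsection{The cone of frames}
Consider the real Clifford algebra generated by $\gamma_0,\dots,\gamma_n$, with each generator squaring to $-1$ and with the monomials orthonormal. Left and right multiplication by unit vectors are skew-adjoint isometries. Let $E$ be the even part, on which $\Spin(n)$ acts from the left, and put $\cl_i\Psi=\gamma_i\gamma_0\Psi$. Then $\cl_i\cl_j\Psi=\gamma_i\gamma_j\Psi$.

On a spin manifold, the bundle associated with $E$ is the Clifford-linear spinor bundle \cite{LM}, with Clifford multiplication $\cl$. We call its sections \emph{spinors}. In a local orthonormal frame $\{\mathfrak e_i\}$,
\[
\nabla=d+\tfrac14\langle\nabla\mathfrak e_i,\mathfrak e_j\rangle\gamma_i\gamma_j .
\]
All the objects on $E$ defined below are $\Spin(n)$-equivariant, so they can be evaluated on spinors.

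An element $u\in\Spin(n+1)\subset E$ determines the point $q=u^{-1}\gamma_0u$ of $\Sp^n$ and the frame $\mathring f_i=u^{-1}\gamma_iu$ at $q$. This makes $\Spin(n+1)$ the spin frame bundle of $\mathring h$. Through $f_i=\mathcal I\mathring f_i$ it is also the spin frame bundle of $h$. On the cone
\[
\cC=\R_+\cdot\Spin(n+1)\subset E
\]
define
\[
\tau_i=h(dq,f_i),\qquad\omega_{ij}=h(\nabla^hf_i,f_j),\qquad y_i=dz(f_i),\qquad W=|\Psi|^2/\beta .
\]
The structure equations are
\begin{equation}\label{structure}
d\omega_{ij}=\omega_{ik}\wedge\omega_{kj}+h(R^h(\cdot,\cdot)f_i,f_j),\qquad dy_i=\omega_{ij}y_j+\nabla^2_hz(f_i,f_j)\tau_j .
\end{equation}
A ring over a symbol refers to the round data $h=\mathring h$, $\beta=1$, $\mathcal I={\rm Id}$. Differentiating $q$ and $\mathring f_i$ gives, on $\cC$,
\begin{equation}\label{MC}
d\Psi=\left(\tfrac12d\log\mathring W+\tfrac12\mathring\tau_i\gamma_i\gamma_0-\tfrac14\mathring\omega_{ij}\gamma_i\gamma_j\right)\Psi .
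\end{equation}

\subsection{The nonlinear Killing connection}
On $\cC$ put $\alpha_{ij}=W\omega_{ij}$, and define tangent vector fields $B_k$ by
\begin{equation}\label{B}
\tau_i(B_k)=z\delta_{ik},\qquad\omega_{ij}(B_k)=y_i\delta_{jk}-y_j\delta_{ik},\qquad dW(B_k)=-Wy_k .
\end{equation}
Put also $Y_i=\alpha_{ij}(B_j)=(n-1)Wy_i$.

Where $z\neq0$, the frame $zf_i$ is orthonormal for $b=z^{-2}h$, and its connection forms are $\omega_{ij}-z^{-1}(y_i\tau_j-y_j\tau_i)$. These forms vanish on $B_k$. Consider the tautological spinor $\Psi_0$ of the metric $b$, whose value in the spin frame $u$ is $|q_0|^{-1/2}u$. It follows that
\begin{equation}\label{taut}
W(\Psi_0)=1/|z|,\qquad\nabla^b_k\Psi_0=B_k(\Psi_0).
\end{equation}
From \eqref{B} we also get, for any $C^1$ vector field $S$ on $\Sp^n$,
\begin{equation}\label{divS}
d\big(Wh(S,f_i)\big)(B_i)=W\big(z\dv_hS-n\,dz(S)\big).
\end{equation}

By \eqref{MC} and the identity $u\gamma_0u^{-1}=q_0\gamma_0+\mathring y_i\gamma_i$, the round objects are the restrictions to $\cC$ of
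\begin{equation}\label{round}
\begin{gathered}
\mathring W=|\Psi|^2,\qquad\mathring\alpha_{ij}=-2\langle\gamma_i\gamma_j\Psi,d\Psi\rangle\quad(i\neq j),\\
\mathring B_i=\tfrac12\gamma_i\Psi\gamma_0,\qquad\mathring Y_i=-(n-1)\langle\Psi,\gamma_i\Psi\gamma_0\rangle ,
\end{gathered}
\end{equation}
which are defined on all of $E$. The equation $\nabla_i\Psi=\mathring B_i(\Psi)$ is a real form of the imaginary Killing equation.

To extend the other objects, let $N=\dist(\Psi,\cC)/|\Psi|$. Fix $N_0>0$ such that the nearest point projection $\pi$ onto $\cC$ is smooth on $\{N<2N_0\}$. Let $\chi\geq0$ be a cutoff function of $N$, supported in that set and equal to $1$ for $N\leq N_0$. Write $q(\Psi)=q(\pi\Psi)$ and $\Psi^\perp=\Psi-\pi\Psi$. Set
\begin{equation}\label{ext}
\begin{aligned}
W&=\mathring W+\chi\,\pi^*(W-\mathring W),\qquad\alpha_{ij}=\mathring\alpha_{ij}+\chi\,\pi^*(\alpha_{ij}-\mathring\alpha_{ij}),\\
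B_i&=\mathring B_i+B_i',\qquad B_i'=\chi\,(B_i-\mathring B_i)\circ\pi,\\
Y_i&=\mathring Y_i+\chi\,\pi^*(Y_i-\mathring Y_i)+d\mathring\alpha_{ji}(B_j',\Psi^\perp).
\end{aligned}
\end{equation}
These have the same homogeneity as the objects in \eqref{round}. By Lemma \ref{extension}, they differ from them by $O(\eps)$ in $C^1$ on the unit sphere of $E$. In particular $W\geq|\Psi|^2/2$, and $B_i'$ is $C\eps$-Lipschitz on $E$.

\begin{definition}
The \emph{nonlinear Killing connection} of the model, and its Dirac operator, are
\[
\widehat\nabla_i\Psi=\nabla_i\Psi-B_i(\Psi),\qquad\widehat D\Psi=\cl_i\widehat\nabla_i\Psi .
\]
The \emph{Witten field} and the \emph{defect} of a spinor $\Psi$ are
\[
Z_i=\alpha_{ij}(\nabla_j\Psi)-Y_i(\Psi),\qquad\mathcal D(\Psi)=|\Psi|^2\big(N^2+\chi\,\delta(q)^2\big).
\]
\end{definition}

The defect vanishes exactly when $\Psi=0$ or $\Psi$ is a point of $\cC$ lying over $L$.

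\subsection{The Lichnerowicz formula}
For $p=(p_1,\dots,p_n)\in E^n$ define, at each point of $E\setminus\{0\}$,
\begin{gather*}
\mathcal Q(p)=\tfrac12d\alpha_{ij}(p_i,p_j),\qquad\mathcal L_i=d\alpha_{ji}(B_j,\cdot)-dY_i,\\
\mathcal M=\mathcal Q(B)-dY_i(B_i)-\tfrac12n(n-1)W .
\end{gather*}

\begin{proposition}\label{lich}
Let $\Psi$ be a $C^2$ spinor on a spin manifold $(M,g)$. Then $Z$ is locally Lipschitz, and almost everywhere
\begin{equation}\label{lichf}
\dv Z=\tfrac12W\big(R_g+n(n-1)\big)+\mathcal Q(\widehat\nabla\Psi)+\mathcal L_i(\widehat\nabla_i\Psi)+\mathcal M ,
\end{equation}
where the right side is taken to be zero on $\{\Psi=0\}$.
\end{proposition}

\begin{proof}
The coefficients of $\alpha_{ij}$ are Lipschitz. On $\{\Psi=0\}$ we have $Z=0$, so $\dv Z=0$ almost everywhere on that set. Elsewhere, in a frame which is parallel at the given point, the skew symmetry of $\alpha_{ij}$ gives
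\[
\nabla_i\big(\alpha_{ij}(\nabla_j\Psi)\big)=\mathcal Q(\nabla\Psi)+\tfrac18\langle R^g(\mathfrak e_i,\mathfrak e_j)\mathfrak e_k,\mathfrak e_l\rangle\,\alpha_{ij}(\gamma_k\gamma_l\Psi).
\]
The contribution of $\mathring\alpha$ to the last term is $\frac12R_g\mathring W$, as in the classical Lichnerowicz formula. Since $\pi$ is equivariant and $\omega,\mathring\omega$ are connection forms,
\begin{equation}\label{vertical}
(\alpha_{ij}-\mathring\alpha_{ij})\big(-\tfrac14a_{kl}\gamma_k\gamma_l\Psi\big)=(W-\mathring W)a_{ij}
\end{equation}
for every skew matrix $a$. So $\alpha-\mathring\alpha$ contributes $\frac12R_g(W-\mathring W)$. Finally, subtract $dY_i(\nabla_i\Psi)$ and substitute $\nabla\Psi=\widehat\nabla\Psi+B$.
\end{proof}

The static equations enter through the next estimate.

\begin{proposition}\label{errors}
At every point of $E\setminus\{0\}$, and for every $p\in E^n$,
\[
\mathcal Q(p)+\mathcal L_i(p_i)+\mathcal M\geq2|p|^2-2|\cl_ip_i|^2-C\eps\big(|p|^2+\mathcal D\big).
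\]
For the round data the left side equals $2|p|^2-2|\cl_ip_i|^2$.
\end{proposition}

\begin{proof}
We begin with the round data. From $d\mathring\alpha_{ij}(v,v')=-4\langle\gamma_i\gamma_jv,v'\rangle$ we get $\mathring{\mathcal Q}(p)=2|p|^2-2|\cl_ip_i|^2$ and
\[
d\mathring\alpha_{ji}(\mathring B_j,v)=-2(n-1)\langle\gamma_i\Psi\gamma_0,v\rangle=d\mathring Y_i(v).
\]
Moreover $d\mathring Y_i(\mathring B_i)=-n(n-1)|\Psi|^2$. In general
\begin{equation}\label{Mform}
2\mathcal M=\mathcal L_i(B_i)-dY_i(B_i)-n(n-1)W,
\end{equation}
so $\mathring{\mathcal L}$ and $\mathring{\mathcal M}$ vanish on all of $E$.

For an $\eps$-model, $|\mathcal Q(p)-\mathring{\mathcal Q}(p)|\leq C\eps|p|^2$. Each correction in \eqref{ext} is a finite sum of fixed smooth tensors whose coefficients are pulled back by $\pi$ and are $O(\eps)$ in $C^1$. Hence, for $|\Psi|$ comparable to $1$, both $\mathcal L$ and $\mathcal M$ are $O(\eps)$, together with their derivatives of order at most two along the fibers of $\pi$. This settles the region $N\geq N_0$. By homogeneity, Taylor's formula along the fibers and Lemma \ref{extension}(3), it remains to show that at points of $\cC$
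\begin{equation}\label{three}
|\mathcal L|\leq C|\Psi||\mathcal E|,\qquad\mathcal M=-\tfrac12W\mathcal R,\qquad|\partial_\zeta\mathcal M|\leq C|\mathcal L||\zeta|
\end{equation}
for all vectors $\zeta$ normal to $\cC$.

On such a vector, $d\pi(\zeta)=0$, so $d\alpha_{ji}(B_j,\zeta)=d\mathring\alpha_{ji}(\mathring B_j+B_j',\zeta)=dY_i(\zeta)$. Thus $\mathcal L_i(\zeta)=0$. This is the purpose of the last term in \eqref{ext}. On vectors tangent to $\cC$, \eqref{structure} and \eqref{B} give
\begin{align*}
W^{-1}d\alpha_{ji}(B_j,\cdot)&=\omega_{ij}y_j+(n-1)y_i\,d\log W+(n-2)\omega_{ij}y_j-z\Ric_h(f_i,f_j)\tau_j\\
&=W^{-1}dY_i-\mathcal E(f_i,f_j)\tau_j .
\end{align*}
So $\mathcal L_i=-W\mathcal E(f_i,f_j)\tau_j$ there, which proves the first claim in \eqref{three}. By \eqref{divS}, $dY_i(B_i)=(n-1)W(z\Delta_hz-n|dz|_h^2)$. The second claim now follows from \eqref{Mform}.

The third claim does not use the static equations, and it is preserved under $C^2$ convergence of $(h,\beta,\mathcal I)$. So we may assume that these data are smooth and, by continuity, that $z\neq0$ at the given point. Work on $\{z\neq0\}$ with the metric $z^{-2}h$. Let $\zeta$ be a compactly supported spinor which is everywhere normal to $\cC$ at $\Psi_0$. The integral of \eqref{lichf} for $\Psi_0+t\zeta$, over a neighborhood of the support of $\zeta$, does not depend on $t$. Differentiate at $t=0$. Since $\widehat\nabla\Psi_0=0$ and $dW(\zeta)=0$, we get
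\[
\int\Big(\mathcal L_i\big(\nabla_i\zeta-dB_i(\zeta)\big)+\partial_\zeta\mathcal M\Big)=0 .
\]
Only the tangential part of $\nabla_i\zeta$ contributes. By the Weingarten formula for $\cC\subset E$, this part is pointwise linear in $\zeta$, and is bounded by $C|\zeta||\nabla\Psi_0|/|\Psi_0|\leq C|\zeta|$. So the integrand contains no derivatives of $\zeta$, and it must vanish identically. This proves the third claim.
\end{proof}

\subsection{Boundary conditions}
Let $(M,g)$ be as in Theorem \ref{main}. Assign to $\Sigma$ the wall $\Gamma_s$, and to $\partial M\setminus\Sigma$ the wall $\Gamma_\infty$. With $m$ as in \eqref{walls}, the two definitions of $\lambda$ agree.

\begin{definition}
A spinor satisfies the \emph{boundary condition} if along $\partial M$, in frames with $\mathfrak e_n=\eta$, it takes values in
\[
E_m=\{\Psi\in E:\ \gamma_n\Psi=\Psi m\}.
\]
\end{definition}

This plays the role of the $\theta$-boundary condition of \cite{AdL2}; for its form, compare \cite{Br}. The space $E_m$ is the fixed space of the orthogonal involution $\mathcal T\Psi=-\gamma_n\Psi m$. This involution anticommutes with $\cl_n$, and with $\cl_n\cl_j$ for $j<n$. So the condition is a self-adjoint elliptic local boundary condition for the Dirac operator \cite{BB}.

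\begin{proposition}\label{bdry}
If $\Psi$ satisfies the boundary condition, then $\langle Z,\eta\rangle=-W\big(H_g-(n-1)\lambda\big)$ on $\partial M$.
\end{proposition}

\begin{proof}
The involution $\mathcal T$ preserves $\cC$, so $\pi$ maps $E_m$ into $\cC\cap E_m$. The latter set consists of the frames over the wall with $\mathring f_n=m$, that is, with $f_n=\nu$. The wall is totally geodesic for both metrics, so $\omega_{nj}$ and $\mathring\omega_{nj}$ vanish on $\cC\cap E_m$. The form $\mathring\alpha_{nj}$ vanishes on $E_m$ because $\cl_n\cl_j$ anticommutes with $\mathcal T$. Hence $\alpha_{nj}$ vanishes on $E_m$.

For $j<n$ we have $\nabla_j\Psi=\frac12\sum_{k<n}\Pi_{jk}\gamma_n\gamma_k\Psi$ modulo $E_m$. By \eqref{round} and \eqref{vertical}, it follows that $\alpha_{nj}(\nabla_j\Psi)=-WH_g$.

Next, $\mathring Y_n=-(n-1)\lambda\mathring W$ on $E_m$, and $Y_n=-(n-1)\lambda W$ on $\cC\cap E_m$ by \eqref{wallcond}. At a point of $\cC\cap E_m$ and for $j,k<n$, both $B_j$ and $\mathring B_j$ project to vectors tangent to the wall, and $\omega_{nk}(B_j)=\mathring\omega_{nk}(\mathring B_j)=-\lambda\delta_{jk}$. So $B_j-\mathring B_j\in E_m$, and the last term of $Y_n$ in \eqref{ext} vanishes on $E_m$. Thus $Y_n=-(n-1)\lambda W$ on $E_m$.
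\end{proof}

\subsection{A Poincar\'e inequality for the defect}
Put $w=\gamma_0+s\gamma_1$ if $s<\infty$, and $w=\gamma_0$ otherwise. Define $X_i(\Psi)=\langle\Psi,\gamma_i\Psi w\rangle$. Then
\begin{equation}\label{X}
dX_i(\mathring B_i)=n|\Psi|^2\ \text{ on }E,\qquad X_n=-\langle m,w\rangle|\Psi|^2\leq0\ \text{ on }E_m .
\end{equation}

\begin{lemma}\label{lyap}
There is a smooth $\Spin(n)$-invariant function $\Theta$ on $E\setminus\{0\}$, homogeneous of degree zero and depending only on $n$ and $s$, such that
\[
C^{-1}N^2\leq\Theta\leq CN^2,\qquad X_i\,d\Theta(\mathring B_i)\geq-\tfrac52|\Psi|^2\Theta .
\]
\end{lemma}

\begin{proof}
The linear maps $\mathring B_i$, together with $\Spin(n)$, generate a representation of $\Spin(n,1)$ on $E$ which preserves $\cC$. Each group element has the form $P=k\exp(d\mathring B_1)k'$, with $k,k'\in\Spin(n)$ and $d\geq0$. Since $\mathring B_1$ is symmetric with eigenvalues $\pm1/2$, we have $\|P\|=\|P^{-1}\|=e^{d/2}$. Therefore
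\begin{equation}\label{contract}
e^{-d}N(\Psi)\leq N(P\Psi)\leq e^dN(\Psi).
\end{equation}
If $\Psi\in\cC$ and $q_0\neq0$, then $\mathring B_1$ generates the hyperbolic geodesic flow. So $d$ is the hyperbolic distance between $q=q(\Psi)$ and $q'=q(P\Psi)$, that is,
\[
\cosh d=1+\frac{|q-q'|^2}{2q_0q_0'} .
\]

Let $\varphi_t$ be the flow of the vector field $|\Psi|^{-2}X_i\mathring B_i$. Then $\varphi_t\Psi=P_t\Psi$, for group elements $P_t$ depending continuously on $\Psi$. On $\cC$ we have $X_i=-|\Psi|^2\langle\mathring f_i,w\rangle$, so the base point moves by
\[
\dot q=-q_0\big(w-\langle w,q\rangle q\big),\qquad\dot q_0=-q_0\big(1-q_0\langle w,q\rangle\big).
\]
The second equation gives $\frac{d}{dt}|q_0|^{-1}\leq|q_0|^{-1}+|w|$. Hence $|q_0(t)|\geq C^{-1}e^{-t}|q_0(0)|$ for $t\geq0$. We also have $|q(t)-q(0)|\leq C|q_0(0)|$. This is trivial if $|q_0(0)|\geq1/(2|w|)$, and otherwise it follows from $|q_0(t)|\leq e^{-t/2}|q_0(0)|$.

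So $P_t$ has $e^d\leq Ce^t$ when $\Psi\in\cC$ and $q_0\neq0$, and by continuity for all $\Psi\in\cC$. Fix $T$ with $Ce^T<e^{5T/4}$. By compactness, $P_T$ has $e^d\leq e^{5T/4}$ on a conical neighborhood of $\cC$. Define
\[
\Theta_0=\int_0^Te^{5t/2}N^2\circ\varphi_t\,dt .
\]
By \eqref{contract}, this function is comparable to $N^2$. Near $\cC$ it is smooth, and its derivative along the flow is
\[
-\tfrac52\Theta_0+e^{5T/2}N^2\circ\varphi_T-N^2\geq-\tfrac52\Theta_0 .
\]
Take $\Theta=\kappa(\Theta_0)$, where $\kappa$ is smooth and concave, equals the identity near $0$, and is constant beyond a sufficiently small value. Since $0\leq t\kappa'(t)\leq\kappa(t)$, the differential inequality is preserved.
\end{proof}

\begin{proposition}\label{poincare}
Let $\Psi$ be a $C^1$ spinor on $M$ which satisfies the boundary condition and whose defect has compact support. Then
\[
\int_M\mathcal D(\Psi)\leq C\int_M|\widehat\nabla\Psi|^2 .
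\]
\end{proposition}

\begin{proof}
Write $p=\widehat\nabla\Psi$, so that $\nabla\Psi=\mathring B+B'+p$. Since $d\Theta$ vanishes along $\cC$, we have $|d\Theta|\leq CN/|\Psi|$. For the same reason, the Hessian of $\Theta$ at $\pi\Psi$ annihilates the tangent vector $B_i'$, so $|d\Theta(B_i')|\leq C\eps N^2$. By \eqref{X} and Lemma \ref{lyap},
\[
\dv(\Theta X)\geq\big(n-\tfrac52\big)\Theta|\Psi|^2-C\eps N^2|\Psi|^2-CN|\Psi||p| .
\]
The field $\Theta X$ has compact support and non-positive flux through $\partial M$. Since $n\geq3$, integration gives
\begin{equation}\label{first}
\int_MN^2|\Psi|^2\leq C\int_M|p|^2 .
\end{equation}

To control $\delta$ we use a vector field $S=\varrho f(\phi)\partial_\phi$ on $\Sp^n$ which vanishes on $L$. It satisfies
\[
q_0\dv_{\mathring h}S-n\,dq_0(S)=\varrho^2G,\qquad G:=f'\cos\phi+nf\sin\phi .
\]
We prescribe $G$ on $[\theta,3\pi/2]$ and solve for $f$ by
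\[
f(\phi)=\cos^n\phi\int_{\phi_0}^\phi G(t)\cos^{-n-1}t\,dt .
\]
If $s=\infty$, take $G=\cos^2\phi$ and $\phi_0=\pi$. If $s<\infty$, take $G=\kappa(\phi)(1+\sin\phi)$, where $\kappa$ is a smooth non-decreasing cutoff which vanishes near $\theta$ and equals $1$ outside an arbitrarily short interval starting at $\theta$. In this case take $\phi_0=\theta$ for $\phi<\pi/2$, and $\phi_0=\theta+\pi$ for $\phi>\pi/2$.

Let $\phi_1\in\{\pi/2,3\pi/2\}$ and $c=G(\phi_1)/n$. Then $f-c$ solves the same equation near $\phi_1$, with right side $O(\cos^2\phi)$. Since $n\geq3$, the integral formula gives $f=c+O(\cos^2\phi)$ and $f'=O(\cos\phi)$ there. So $f$ and $S$ are of class $C^1$. Using also that $G$ is monotone on $[\theta,\pi/2]$, we obtain
\begin{equation}\label{fG}
|f|+|f'\cos\phi|+f^2+f'^2\leq CG,
\end{equation}
with $C$ independent of $\kappa$.

On $\cC$ put $U_i=|\Psi|^2\mathring h(S,\mathring f_i)$. By \eqref{divS}, $dU_i(\mathring B_i)=|\Psi|^2\varrho^2G$. The vector $B_i-\mathring B_i$ has length $O(\eps|\Psi|)$, and its projection to $\Sp^n$ has length $O(\eps|q_0|)$. So \eqref{fG} gives, on $\cC$,
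\[
dU_i(B_i)\geq(1-C\eps)|\Psi|^2\varrho^2G,\qquad|dU|\leq C|\Psi|\varrho\sqrt G .
\]
Now $d\pi(\nabla_i\Psi)=B_i(\pi\Psi)+O(N|\Psi|+|p|)$, and $d\chi$ is supported where $N\geq N_0$. Therefore
\[
\dv\big(\chi\,U(\pi\Psi)\big)\geq C^{-1}\chi|\Psi|^2\varrho^2G-C\big(N^2|\Psi|^2+|p|^2\big).
\]
This field has compact support. It vanishes on $\Sigma$, because $S=0$ on $\Gamma_s$. On $\partial M\setminus\Sigma$ its normal component has the sign of $\langle S,\gamma_0\rangle=-\varrho^2f\sin\phi$, which is non-positive on $\Gamma_\infty$. Integrating and using \eqref{first}, we get
\[
\int_M\chi|\Psi|^2\varrho^2G\leq C\int_M|p|^2 .
\]
Let $\kappa$ increase to $1$. In the limit $\delta^2\leq C\varrho^2G$, which finishes the proof.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

We first transplant $\Psi_0$ to $M$. Identify $M_{\rm ext}$ with the end of $\Hy^n_s$, and orient $M$ accordingly. The end is simply connected, so the two spin structures agree on it. Let $\mathcal A:(TM_{\rm ext},b)\to(TM_{\rm ext},g)$ be the isometry which preserves $\ker dx_1$ and its co-orientation, and is symmetric and positive on $\ker dx_1$. In a $b$-orthonormal frame,
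\[
\mathcal A_{ij}=\delta_{ij}-\tfrac12e_{ij}+a_{ij}+O(r^{-2\sigma}),
\]
where $a=O(r^{-\sigma})$ is skew, and these estimates hold with one derivative. Since $\mathcal A$ preserves $T\Sigma$, we have $a(\vartheta,\eta)=\frac12e(\vartheta,\eta)+O(r^{-2\sigma})$ along $\Sigma$.

Let $\Psi_*$ be the spinor corresponding to $\Psi_0$ under $\mathcal A$, multiplied by a cutoff function which is supported in $M_{\rm ext}$ and equals $1$ for large $r$. It is $C^2$, it satisfies the boundary condition, and its defect has compact support.

\begin{lemma}\label{flux}
We have $\widehat\nabla\Psi_*\in L^2$. The limit \eqref{mass} exists, and the flux of $Z(\Psi_*)$ through $S_r^{n-1}$ tends to $\mathfrak m/2$.
\end{lemma}

\begin{proof}
For large $r$, \eqref{taut} gives
\[
\widehat\nabla_k\Psi_*=(\mathcal A_{kl}-\delta_{kl})B_l+\tfrac14\kappa_{kij}\gamma_i\gamma_j\Psi_*,
\]
where
\[
\kappa_{kij}=\tfrac12(\nabla_ie_{jk}-\nabla_je_{ik})+\nabla_ka_{ij}+O(r^{-2\sigma})
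\]
is the difference of the connection forms of $g$ and $b$. So $\widehat\nabla\Psi_*=O(r^{1/2-\sigma})$, which is in $L^2$. On $\cC$ we have $Z_i=\alpha_{ij}(\widehat\nabla_j\Psi_*)$. Using \eqref{B}, $W=V$ and $Wy_i=-\nabla_iV$, we find
\begin{align*}
Z_i&=V(\mathcal A_{jl}-\delta_{jl})(y_i\delta_{jl}-y_j\delta_{il})-V\kappa_{jij}\\
&=\tfrac12\mathbb U_i-\nabla_j(Va_{ij})+O(r^{1-2\sigma}).
\end{align*}
By Stokes' theorem, the flux of the second term through $S_r^{n-1}$ is $-\int_{S_r^{n-2}}Va(\vartheta,\eta)$. So the flux of $Z$ is half the bracket in \eqref{mass}, up to $O(r^{n-2\sigma})$.

This flux converges by Propositions \ref{lich} and \ref{bdry}. Indeed, $\mathcal L$ and $\mathcal M$ vanish at $\Psi_*$ for large $r$, by \eqref{three}, and the remaining terms are integrable.
\end{proof}

Call a spinor a \emph{test spinor} if it is smooth, has compact support and satisfies the boundary condition.

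\begin{proposition}\label{exist}
There is a spinor $\Psi=\Psi_*+\Xi$ with $\widehat D\Psi=0$, where $\Xi$ is a limit of test spinors in $H^1$.
\end{proposition}

\begin{proof}
Let $\mathring\nabla=\nabla-\mathring B$ and $\mathring D=\cl_i\mathring\nabla_i$. The operator $\mathring D\xi=\cl_i\nabla_i\xi-\frac n2\gamma_0\xi\gamma_0$ is linear and formally self-adjoint. Let $\xi$ be a test spinor. Propositions \ref{lich}, \ref{errors} and \ref{bdry} for the round data, together with \eqref{dec}, give $\|\mathring\nabla\xi\|_{L^2}\leq\|\mathring D\xi\|_{L^2}$. Integrating $\dv X(\xi)$ and using \eqref{X} gives $\|\xi\|_{L^2}\leq C\|\mathring\nabla\xi\|_{L^2}$. Thus
\begin{equation}\label{coercive}
\|\xi\|_{H^1}\leq C\|\mathring D\xi\|_{L^2}.
\end{equation}

Let $\mathcal H$ be the closure of the test spinors in $H^1$. Then $\mathring D:\mathcal H\to L^2$ is injective and has closed range. Suppose that $\xi\in L^2$ is orthogonal to the range. By elliptic regularity \cite{BB}, $\xi$ is smooth, satisfies the boundary condition and solves $\mathring D\xi=0$. Since $M$ is complete, there are compactly supported cutoffs $\chi_j\to1$ with $\sup|d\chi_j|\to0$. Applying \eqref{coercive} to $\chi_j\xi$ gives $\xi=0$. So $\mathring D$ is invertible, and its inverse has norm at most $C$.

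The equation $\widehat D(\Psi_*+\Xi)=0$ reads
\[
\mathring D\Xi=-\widehat D\Psi_*+\cl_i\big(B_i'(\Psi_*+\Xi)-B_i'(\Psi_*)\big).
\]
Since $B'$ is $C\eps$-Lipschitz, the contraction principle gives a solution in $\mathcal H$.
\end{proof}

We can now prove a Witten-type inequality relative to the model.

\begin{theorem}\label{witten}
The spinor $\Psi$ of Proposition \ref{exist} satisfies
\begin{equation}\label{wittenf}
\mathfrak m\geq\int_M\Big(2|\widehat\nabla\Psi|^2+W\big(R_g+n(n-1)\big)\Big)+2\int_{\partial M}W\big(H_g-(n-1)\lambda\big),
\end{equation}
and $\int_M\mathcal D(\Psi)\leq C\int_M|\widehat\nabla\Psi|^2$.
\end{theorem}

\begin{proof}
Let $\xi_j\to\Xi$ be test spinors and put $\Psi_j=\Psi_*+\xi_j$. Integrate \eqref{lichf} for $\Psi_j$, using Proposition \ref{bdry} on $\partial M$ and Lemma \ref{flux} at infinity. On the other ends $\Psi_j$ vanishes outside a compact set. By Proposition \ref{errors},
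\begin{align*}
\tfrac12\mathfrak m\geq{}&\tfrac12\int_MW(\Psi_j)\big(R_g+n(n-1)\big)+\int_{\partial M}W(\Psi_j)\big(H_g-(n-1)\lambda\big)\\
&+\int_M\Big((2-C\eps)|\widehat\nabla\Psi_j|^2-2|\widehat D\Psi_j|^2-C\eps\mathcal D(\Psi_j)\Big).
\end{align*}
By Proposition \ref{poincare}, the last line is at least $\|\widehat\nabla\Psi_j\|^2_{L^2}-2\|\widehat D\Psi_j\|^2_{L^2}$, once $\eps$ is small in terms of $n$ and $s$.

Since $B$ is Lipschitz, $\widehat\nabla\Psi_j\to\widehat\nabla\Psi$ and $\widehat D\Psi_j\to0$ in $L^2$. Along a subsequence, $\Psi_j\to\Psi$ almost everywhere on $M$ and on $\partial M$. So \eqref{wittenf} follows from \eqref{dec} and Fatou's lemma. The second assertion follows in the same way from Proposition \ref{poincare}, because $\mathcal D$ is lower semicontinuous.
\end{proof}

By \eqref{dec} and \eqref{wittenf}, $\mathfrak m\geq0$. Suppose now that $\mathfrak m=0$. Then $\nabla_i\Psi=B_i(\Psi)$ and $\mathcal D(\Psi)=0$ almost everywhere. The first equation shows that $\Psi$ is $C^1$ and $|\nabla\Psi|\leq C|\Psi|$. Since $\Psi_*\notin L^2$, the spinor $\Psi$ is not identically zero, and so it vanishes nowhere. The second equation then shows that $\Psi$ takes values in $\cC$, and that $\Phi=q\circ\Psi$ maps $M$ into $L$. By \eqref{B},
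\begin{equation}\label{dPhi}
d\Phi(\mathfrak e_i)=zf_i .
\end{equation}

In particular $|d(z\circ\Phi)|\leq C\,z\circ\Phi$, so $z\circ\Phi$ is either identically zero or everywhere positive. In the first case $\Phi$ is a constant $q'$. Then $|\Psi-\Psi_*|^2\geq C^{-1}V|q-q'|^2$ at each point $q$ far out in $M_{\rm ext}$, which contradicts $\Xi\in L^2$.

So $\Phi$ maps $M$ to $\Hy^n_s$, and \eqref{dPhi} says that $\Phi^*b=g$. By the boundary condition, $\Phi$ maps $\Sigma$ into $\Sigma_s$ and $\partial M\setminus\Sigma$ into $\Gamma_\infty$. Since $z=0$ on $\Gamma_\infty$, we have $\partial M=\Sigma$. Interior points go to interior points, because $d\Phi$ is invertible and the image lies in $\Hy^n_s$. As $M$ is complete, $\Phi$ is a Riemannian covering. It is an isometry because $\Hy^n_s$ is simply connected. This proves Theorem \ref{main}.

\section{Examples of models}\label{examples}

\subsection{Empty boundary}
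The metric $\mathring b+x_0^2dt^2$ on $\Hy^n\times\Sp^1$ is hyperbolic. So its gauged linearized Einstein operator is an isomorphism on the weighted H\"older spaces of every weight in $(0,n)$ \cite{Lee}. Let $\bar h$ be close to the round metric in the $C^\infty$ topology. The implicit function theorem then gives an Einstein metric with conformal infinity $[\bar h+dt^2]$; see \cite{GL,Lee,ACD2}. It is the sum of a smoothly compactifiable approximate solution and a correction in the weighted space $C^{2,\alpha}_{5/2}$, and both depend continuously on $\bar h$.

The solution is locally unique in its gauge, so it inherits the rotations and the reflection of $\Sp^1$. Hence it has the form $b+V^2dt^2$, with $(b,V)$ static. After compactification, the correction is $C^2$ up to the boundary and its $2$-jet vanishes there. So $(b,V)$ is an $\eps$-model with $s=\infty$, and $\eps\to0$ as $\bar h$ tends to the round metric. Theorem \ref{main} now gives Corollary \ref{ground}.

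\subsection{Totally geodesic boundary}
If $\bar h$ is invariant under $x_1\mapsto-x_1$, then so is $(b,V)$. Its restriction to $\Hy^n_0$ is an $\eps$-model with $s=0$.

\subsection{Arbitrary $s$}
Let $n\geq4$, and let $(b',V')$ be one of the solutions above on $\Hy^{n-1}$. With $x_1=\sinh\rho$, put
\[
b=d\rho^2+\cosh^2\rho\;b',\qquad V=\cosh\rho\;V'.
\]
Then $b+V^2dt^2$ is an Einstein warped product whose slices are umbilical with principal curvatures $\tanh\rho$. So $(b,V)$ solves \eqref{static} and \eqref{staticbd} on every $\Hy^n_s$. Here $\sin\phi=\tanh\rho$, $h=h'+z'^2d\phi^2$ and $\beta=\beta'$.

Use Fermi coordinates for the optical metric of the approximate solution, with $d$ the distance to the boundary. By \eqref{wallcond}, that metric has no term linear in $d$, and $\beta'=1+O(d^2)$. Hence $h$ and $\beta$ are $C^2$ in the variables $(d\cos\phi,d\sin\phi)$, and they are $C^2$-close to the round data. This gives an infinite dimensional family of $\eps$-models for every $s$.

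\subsection{An explicit family for $n=3$}
Let $s<0$, $P(v)=s^2+v^2+\kappa v^3$ and $G(u)=1-u^2-\kappa u^3$, with $\kappa$ small. The AdS C-metric \cite{EHM} gives the static pair
\[
b=\frac{1+s^2}{(u-v)^2}\left(\frac{dv^2}{P(v)}+\frac{du^2}{G(u)}+G(u)\,d\psi^2\right),\qquad V=\frac{\sqrt{(1+s^2)P(v)}}{|s|(u-v)} .
\]
Consider the region $0\leq v<u\leq u_1$, where $u_1$ is the root of $G$ near $1$, and choose the period of $\psi$ so that the axis $u=u_1$ is smooth. The boundary $v=0$ satisfies \eqref{staticbd} with $\lambda=\lambda_s$. For $\kappa=0$ this is $(\Hy^3_s,\mathring b,x_0)$, and the compactified data depend smoothly on $\kappa$. So for small $\kappa\neq0$ we obtain explicit rigid static domains which are not locally hyperbolic.

\end{document}
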